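\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Fbar}{{\overline{\mathbb F}_p}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title{\bf The number of Newton polygons of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Abelian varieties of dimension $g$ in characteristic $p$ have
$\exp((c+o(1))g^{2/3})$ possible Newton polygons. A dimension count suggests
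that at most $\exp(g^{1/3+o(1)})$ of them should come from curves.
We prove that, for every $p$, Jacobians of curves of compact type realize
$\exp(g^{2/3-o(1)})$ Newton polygons, and that smooth curves of genus at most
$g$ realize $g^{2-o(1)}$ different slopes. Both exponents are best possible.
These two results use a recent theorem on primitive roots.
Without it, we show that smooth curves of genus $g$ realize at least
$\exp(c_pg^{2/5})$ Newton polygons. Hence almost every Newton stratum which
meets the open Torelli locus does so in an unlikely intersection.
\bigskip

\noindent\textbf{Keywords:} Newton polygons, Jacobians, Torelli locus,
Cyclic covers, Unlikely intersections

\noindent\textbf{2020 Mathematics Subject Classification:} 11G20, 14H40, 14G17, 11P82
\end{abstract}

\section{Introduction}

Fix a prime number $p$. The isogeny class of the $p$-divisible group of an
abelian variety of dimension $g$ over $\Fbar$ is recorded by a
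{\it symmetric Newton polygon} of height $2g$. This is a lower convex graph
from $(0,0)$ to $(2g,g)$ with integral breaking points and slopes in $[0,1]$,
in which the slopes $\lambda$ and $1-\lambda$ have the same multiplicity.
All such polygons come from abelian varieties. Harashita \cite{H} found an
asymptotic formula for their number $\cN_{\rm sym}(g)$, which implies
\begin{equation}\label{Harashita}
\log \cN_{\rm sym}(g)\sim
\frac34\left(\frac{2\zeta(3)}{\zeta(2)}\right)^{1/3}(2g)^{2/3}.
\end{equation}
It is a long-standing problem to decide which of these polygons come from
curves. In this paper we ask how many do.

Let $\cJ_p^\circ(g)$ be the number of Newton polygons of Jacobians of smooth
projective curves of genus $g$ over $\Fbar$. Let $\cJ_p(g)$ be the same number
for stable curves of compact type. These count the Newton strata of the moduli
space $\cA_g$ of principally polarized abelian varieties which meet the open
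and the closed Torelli locus, respectively. The Torelli locus has dimension
$3g-3$, and its intersection with a stratum of larger codimension is called
{\it unlikely}. Oort \cite[Expectation 8.5.4]{O2} expected such an intersection
to be empty when the slopes have large denominators. At most
$\exp(g^{1/3+o(1)})$ strata have codimension $\le 3g-3$
(Proposition \ref{Likely}), so the dimension count suggests the exponent $1/3$
for Jacobians.

The true exponent is $2/3$, the same as for all abelian varieties.
Our main theorem (Theorem \ref{Main1}) gives
\[
\frac{g^{2/3}}{(\log g)^4}\le \log\cJ_p(g)\ll g^{2/3}
\]
for every $p$ and all large $g$. There are two companion results for smooth
curves. Of the roughly $g^2$ slopes which are possible in dimension at most
$g$, at least $g^2/(\log g)^9$ occur for smooth curves of genus at most $g$
(Theorem \ref{Main2}); the dimension count accounts for only $O(g\log g)$.
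Also $\log\cJ_p^\circ(g)\gg g^{2/5}$ (Theorem \ref{Main3}), so that unlikely
intersections are the rule on the open Torelli locus as well.
We do not determine the exponent for $\cJ^\circ_p(g)$; it lies between $2/5$
and $2/3$.

Earlier work has mostly concerned particular polygons or sequences of
polygons. Faber and van der Geer \cite{FG} realized every $p$-rank, and Pries
\cite{P} realized every polygon of $p$-rank at least $g-4$. Infinite sequences
of unlikely intersections were constructed by Li, Mantovan, Pries and Tang
\cite{LMPT2} from tame cyclic covers, and by Kramer-Miller \cite{KM} from wild
ones. Slopes with large denominators were obtained, under congruence
conditions on $p$, from covers branched at three points \cite{LMPT1,Sc}.
We know of no earlier lower bound for $\cJ_p(g)$ which grows faster than a power
of $g$.

We also use cyclic covers of the projective line. The generic Newton polygon
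of such a family is the $\mu$-ordinary one, which is read off from a sum of
sawtooth functions. Bouw \cite{Bo} proved the corresponding statement for the
$p$-rank when $p$ is large. Lin, Mantovan and Singhal \cite{LMS} treated the
whole polygon for large $p$ and at most five branch points, and generic
ordinarity of abelian covers is the subject of a recent paper of Blache
\cite{Bl}. We make no claim of priority for this fact, but we include a short
proof, because we need it when $p$ is much smaller than the degree.
The new step is to solve the inverse problem: we make a sum of very few
sawtooth functions produce a prescribed slope.

In Section \ref{SecCovers} we compute the generic polygon and construct curves
of small genus with a given slope. Section \ref{SecMain} contains the statements
and the proofs of the three theorems, and a variant in which $p$ varies.
In Section \ref{SecCompare} we compare them with the dimension count and give a
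small example.

\section{Cyclic covers and their slopes}\label{SecCovers}

We write $\langle\theta\rangle$ for the fractional part of $\theta$. Put
$B(\theta)=\langle\theta\rangle-1/2$ for $\theta\notin\Z$ and $B(\theta)=0$ for
$\theta\in\Z$. The function $B$ is odd. A Newton polygon is identified with its
multiset of slopes, and the Newton polygon of a curve means that of its
Jacobian.

\subsection{The generic Newton polygon}

Let $m\ge2$ be prime to $p$. A {\it datum} modulo $m$ is a tuple
$(a_1,\ldots,a_N)$ of non-zero elements of $\Z/m\Z$ which generate $\Z/m\Z$ and
have sum zero. Over the space $U$ of $N$-tuples $t=(t_1,\ldots,t_N)$ of distinct
points of the affine line over $\Fbar$, the equation
\[
y^m=\prod_{i=1}^N(x-t_i)^{a_i}
\]
defines a family of smooth projective connected curves $C_t$ with an action of
$\mu_m$. The cover is unramified at infinity, and its genus $g$ is given by
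\begin{equation}\label{Genus}
2g=2-2m+\sum_{i=1}^N\bigl(m-\gcd(a_i,m)\bigr).
\end{equation}
For $\tau\in\Z/m\Z$, a subscript $\tau$ denotes the eigenspace on which $\mu_m$
acts as it does on $y^\tau$. The invariant part of the first cohomology is
zero. For $\tau\ne0$ we have
\begin{equation}\label{Signature}
d(\tau):=\dim H^1(C_t,\cO)_\tau
=-1+\sum_{i=1}^N\left\langle\frac{a_i\tau}{m}\right\rangle,
\end{equation}
see \cite[Section 2.3]{LMPT2}. The dimension of $H^1_{\rm dR}(C_t)_\tau$ is
$d(\tau)+d(-\tau)$, which equals $\#\{i\mid a_i\tau\ne0\}-2$. It depends only on
the orbit $\fo$ of $\tau$ under multiplication by $p$, and we denote it by
$n(\fo)$.

\begin{prop}\label{Generic}
For all $t$ in a dense open subset of $U$, the Newton polygon of $C_t$ is as
follows. Each orbit $\fo\ne\{0\}$ and each $r=1,\ldots,n(\fo)$ contribute the
slope
\begin{equation}\label{Slope}
\frac{\#\{\tau\in\fo\mid d(\tau)<r\}}{\#\fo}
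\end{equation}
with multiplicity $\#\fo$.
\end{prop}

The proof compares the horizontality of Frobenius with the Kodaira--Spencer
map. This is a familiar technique, used for instance by Ogus \cite{Og} for K3
surfaces.

Let $C$ be the generic fiber, over $K=\Fbar(t_1,\ldots,t_N)$. Put
$H=H^1_{\rm dR}(C/K)$ and $\omega=H^0(C,\Omega^1_{C/K})\subset H$, so that
$\omega_\tau$ has codimension $d(\tau)$ in $H_\tau$. Let $\nabla_i$ be the
Gauss--Manin connection along $\partial/\partial t_i$. We call a $K$-subspace
$E\subset H_\tau$ {\it horizontal} if it is stable under all $\nabla_i$, and
{\it transversal} if $E\cap\omega_\tau=0$ or $E+\omega_\tau=H_\tau$.

\begin{lem}\label{Transversal}
Every horizontal subspace of $H_\tau$ is transversal.
\end{lem}
\begin{proof}
Suppose that $E$ is horizontal and not transversal. Choose a non-zero
$\alpha\in E\cap\omega_\tau$. The cup product $(\ ,\ )$ pairs $H_\tau$ perfectly
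with $H_{-\tau}$, and the annihilator of $\omega_\tau$ is $\omega_{-\tau}$.
Since $E+\omega_\tau\ne H_\tau$, some non-zero $\beta\in\omega_{-\tau}$
annihilates $E$. Hence
\begin{equation}\label{Vanishing}
(\nabla_i\alpha,\beta)=0\qquad(i=1,\ldots,N).
\end{equation}

The product $\alpha\beta$ is a non-zero $\mu_m$-invariant regular quadratic
differential, so $\alpha\beta=R(x)(dx)^2$ with $R\in K(x)^\times$. At a point
over $t_i$ of ramification index $e$, regularity means
$e\operatorname{ord}_{t_i}R+2(e-1)\ge0$. Thus $R$ has at most a simple pole at
$t_i$. It has no other pole, and it vanishes at infinity. Therefore
$\Res_{x=t_i}R\,dx\ne0$ for some $i$.

Up to sign, $(\nabla_i\alpha,\beta)$ is the Serre pairing of $\alpha\beta$ with
the Kodaira--Spencer class of $\partial/\partial t_i$
(cf.\;\cite[1.4.1]{K1}). Let $D$ be the derivation of $K(C)$ which extends
$\partial/\partial t_i$ and kills $x$. The cover is tame and $D$ kills $x-t_j$
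for $j\ne i$, so $D$ is regular away from the points over $t_i$. At those
points $D+\partial/\partial x$ is regular, because it kills $x-t_i$. Hence the
Kodaira--Spencer class is represented, up to sign, by the principal parts of
$\partial/\partial x$ at the points $P$ over $t_i$. We get
\[
(\nabla_i\alpha,\beta)=\pm\sum_{P}\Res_PR\,dx=\pm m\Res_{x=t_i}R\,dx\ne0,
\]
which contradicts \eqref{Vanishing}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Generic}]
The Newton polygon is constant on a dense open subset of $U$ \cite[2.3]{K2}, so
it suffices to compute it for $C$. The Frobenius and the Verschiebung of the
Jacobian give $K$-linear maps
\[
F:(H_\tau)^{(p)}\to H_{p\tau},\qquad V:H_{p\tau}\to(H_\tau)^{(p)}
\]
with $\ker F=\im V=(\omega_\tau)^{(p)}$ and $\ker V=\im F$ (cf.\;\cite{Od}).
They commute with the connections. For the connection on $H^{(p)}$, the
pull-back of every vector of $H$ is flat, so $E^{(p)}$ is stable for every
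subspace $E$.

Fix $\fo$ and $r$, and put $f=\#\fo$. For $\tau\in\fo$ and a transversal subspace
$E\subset H_\tau$ of dimension $r$, put
\[
E'=\begin{cases}
F(E^{(p)})&\text{if } r\le d(\tau),\\
V^{-1}(E^{(p)})&\text{if } r> d(\tau).
\end{cases}
\]
In the first case $E\cap\omega_\tau=0$. In the second case $E\cap\omega_\tau$ has
dimension $r-d(\tau)$, while $\ker V$ has dimension $d(\tau)$. So in both cases
$E'$ is a subspace of $H_{p\tau}$ of dimension $r$. It is horizontal, and hence
transversal by Lemma \ref{Transversal}. Thus the operation $E\mapsto E'$ can be
repeated indefinitely, starting from any transversal subspace of dimension $r$.

Let $M=\bigoplus M_\tau$ be the first crystalline cohomology of $C$ over
$\overline K$, with its semilinear operators $F$ and $V$. The module $M_\tau$ has
a basis of which all but $d(\tau)$ members lie in $VM$. Since $FV=p$, the map
\[
\Psi_\tau=p^{-\max\{r-d(\tau),0\}}\,{\textstyle\bigwedge^r}F
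\]
sends $\bigwedge^rM_\tau$ into $\bigwedge^rM_{p\tau}$. We claim that, modulo $p$,
it sends a generator of $\bigwedge^rE_{\overline K}$ to a generator of
$\bigwedge^rE'_{\overline K}$. This is clear if $r\le d:=d(\tau)$. If $r>d$, lift
a suitable basis of $E_{\overline K}$ to vectors
$w_1,\ldots,w_d,Vz_{d+1},\ldots,Vz_r$. The image of their wedge product is
\[
Fw_1\wedge\cdots\wedge Fw_d\wedge z_{d+1}\wedge\cdots\wedge z_r.
\]
Modulo $p$, the $Fw_i$ form a basis of $\ker V$, and $V$ sends the $z_i$ to a
basis of $(E\cap\omega_\tau)_{\overline K}$. This proves the claim.

The composite of the $\Psi_\tau$ around the orbit is
\[
p^{-e_r}\,{\textstyle\bigwedge^r}F^f,\qquad
e_r=\sum_{\tau\in\fo}\max\{r-d(\tau),0\}.
\]
It preserves $\bigwedge^rM_\tau$, and by the claim it is not nilpotent modulo
$p$. So its least slope is zero. In other words, the $r$ least slopes of
$(M_\tau,F^f)$ have sum $e_r$. The $r$-th slope is therefore
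$e_r-e_{r-1}=\#\{\tau\in\fo\mid d(\tau)<r\}$. The slopes of $F$ on
$\bigoplus_{\tau\in\fo}M_\tau$ are these numbers divided by $f$, each repeated
$f$ times.
\end{proof}

\subsection{Curves with a prescribed slope}

In this subsection $m$ is prime, and we identify the non-zero residues with
$1,\ldots,m-1$. Then \eqref{Signature} reads
\begin{equation}\label{SignatureB}
d(\tau)=\frac N2-1+\sum_{i=1}^NB\left(\frac{a_i\tau}m\right).
\end{equation}
By \eqref{Slope}, a slope is the relative size of a sublevel set of this sum.
We shall make any initial interval of length less than $m/2$ into a sublevel
set. We use Davenport's theorem \cite{D} that, for every $A>0$,
\begin{equation}\label{Davenport}
\sum_{\nu\le Y}\frac{\mu(\nu)}{\nu}B(\nu\theta)
=-\frac{\sin2\pi\theta}{\pi}+O_A\bigl((\log Y)^{-A}\bigr)
\end{equation}
uniformly for real $\theta$ and $Y\ge2$, where $\mu$ is the M\"obius function.
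The random sampling in the proof below is Maurey's method, which was applied to
threshold functions in \cite{BS}.

\begin{lem}\label{Threshold}
Let $0<\epsilon<1$, let $m$ be a prime which is sufficiently large in terms of
$\epsilon$, and let $1\le j\le(m-1)/2$. There is a datum modulo $m$ with
$N\le(\log m)^{3+\epsilon}$ such that
\[
\max_{1\le\tau\le j}d(\tau)<\min_{j<\tau<m}d(\tau).
\]
\end{lem}
\begin{proof}
Let $\Phi$ be the odd function on $\Z/m\Z$ which is $-1$ on $[1,j]$, is $1$ on
$[m-j,m-1]$, and is zero elsewhere. Its Fourier expansion is
\[
\Phi(\tau)=\sum_{b=1}^{(m-1)/2}\gamma_b\sin\frac{2\pi b\tau}m,\qquad
\gamma_b=-\frac4m\sum_{\tau=1}^j\sin\frac{2\pi b\tau}m.
\]
The last sum has absolute value at most $1/\sin(\pi b/m)\le m/(2b)$. Hence
$|\gamma_b|\le2/b$ and $\sum|\gamma_b|\ll\log m$. Apply \eqref{Davenport} to each
sine, with $Y=\exp((\log m)^{\epsilon/3})$ and $A=6/\epsilon$. This gives
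\[
\Phi(\tau)=-\pi\sum_b\sum_{\nu\le Y}\frac{\gamma_b\mu(\nu)}{\nu}
B\left(\frac{\nu b\tau}m\right)+O_\epsilon\left(\frac1{\log m}\right).
\]
As $Y<m$, no $\nu b$ is divisible by $m$. As $B$ is odd, we can make each
coefficient non-negative by replacing $\nu b$ with $-\nu b$ if necessary. So for
large $m$ there are $c_1,\ldots,c_{m-1}\ge0$ such that
\begin{equation}\label{RealCombination}
\left|\Phi(\tau)-\sum_ac_aB\left(\frac{a\tau}m\right)\right|\le\frac18
\quad\text{for all }\tau,\qquad
L:=\sum_ac_a\ll(\log m)^{1+\epsilon/3}.
\end{equation}
Taking $\tau=1$, we see that $L\ge1$.

Put $n=\lceil64L^2\log m\rceil$. Choose $a_1,\ldots,a_n$ independently, each
being equal to $a$ with probability $c_a/L$. By Hoeffding's inequality, for each
$\tau$ the probability that $\sum_iB(a_i\tau/m)$ differs from its mean by more
than $n/(8L)$ is at most
\[
2\exp\left(-\frac n{32L^2}\right)\le\frac2{m^2}.
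\]
Hence there is a choice for which this happens for no $\tau$. If the sum of the
$a_i$ is not zero modulo $m$, append its negative as one more entry. This changes
$\sum_iB(a_i\tau/m)$ by at most $1/2\le n/(8L)$. We obtain a datum with
$N\le n+1\ll(\log m)^{3+2\epsilon/3}$, and by \eqref{RealCombination}
\[
\left|\frac Ln\sum_{i=1}^NB\left(\frac{a_i\tau}m\right)-\Phi(\tau)\right|\le\frac38
\]
for all $\tau$. The normalized sum is thus at most $-5/8$ for $1\le\tau\le j$, and
at least $-3/8$ for $j<\tau<m$. The lemma follows from \eqref{SignatureB}.
\end{proof}

\begin{prop}\label{Prescribed}
Let $0<\epsilon<1$, let $m\ne p$ be a prime which is sufficiently large in terms
of $\epsilon$ alone, and let $f$ be the order of $p$ modulo $m$. Every fraction
$i/f$ with $0<i<f$ is a slope of a smooth curve over $\Fbar$ of genus at most
$\frac12m(\log m)^{3+\epsilon}$. If $f=m-1$, the curve can be chosen to have at
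most $(\log m)^{3+\epsilon}$ distinct slopes.
\end{prop}
\begin{proof}
By symmetry we may assume $i\le f/2$. One of the orbits of $1$ and $-1$, say
$\fo$, has at least $f/2$ elements in $[1,(m-1)/2]$. Choose $j\le(m-1)/2$ with
$\#(\fo\cap[1,j])=i$, and take the datum of Lemma \ref{Threshold}. Put
$r=\min_{j<\tau<m}d(\tau)$. Then $1\le r\le N-2=n(\fo)$, and $d(\tau)<r$ holds
exactly for $1\le\tau\le j$. By Proposition \ref{Generic}, some $C_t$ with
$t\in U(\Fbar)$ has the slope $i/f$. Its genus is $(m-1)(N-2)/2$. If $f=m-1$,
there is only one non-zero orbit, and so there are at most $N-2$ distinct slopes.
\end{proof}

When $f=m-1$ and $\gcd(i,f)=1$, an abelian variety with slope $i/f$ has dimension
at least $m-1$. The genus is then optimal up to the logarithmic factor.

\section{The order of growth}\label{SecMain}

\subsection{Main results}

\begin{thm}\label{Main1}
For every prime $p$ and all sufficiently large $g$, we have
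\[
\cJ_p(g)\ge\exp\left(\frac{g^{2/3}}{(\log g)^4}\right).
\]
In particular
\[
\lim_{g\to\infty}\frac{\log\log\cJ_p(g)}{\log g}
=\lim_{g\to\infty}\frac{\log\log\cN_{\rm sym}(g)}{\log g}=\frac23.
\]
\end{thm}

Let $\cS_p(g)$ be the number of rationals which occur as a slope of a smooth
curve of genus at most $g$ over $\Fbar$.

\begin{thm}\label{Main2}
For every prime $p$ and all sufficiently large $g$, we have
\[
\frac{g^2}{(\log g)^9}\le\cS_p(g)\le g^2.
\]
\end{thm}

\begin{thm}\label{Main3}
For every prime $p$ there is $c_p>0$ such that
\[
\cJ^\circ_p(g)\ge\exp\left(c_pg^{2/5}\right)
\]
for all sufficiently large $g$.
\end{thm}

The first two theorems use the main result of the preprint \cite{OA}. It states
that, for every integer $a$ which is neither $-1$ nor a square, there is $c>0$
such that
\begin{equation}\label{Artin}
\#\{m\in(x,2x)\mid m\text{ is prime, }a\text{ is a primitive root modulo }m\}
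\ge\frac{cx}{(\log x)^2}
\end{equation}
for all sufficiently large $x$. We apply it with $a=p$. The bound \eqref{Artin}
was known earlier under the generalized Riemann hypothesis, by Hooley \cite{Ho}.
Theorem \ref{Main3} and the variant in Section \ref{SecVariant} do not depend on
\cite{OA}.

\subsection{Proofs of Theorems \ref{Main1} and \ref{Main2}}\label{SecProof12}

Put $\epsilon=1/10$.

\begin{lem}\label{ManySlopes}
Suppose that \eqref{Artin} holds for $a=p$ and for a number $x$ which is
sufficiently large in terms of $c$. Then there is a set $\Lambda\subset(0,1)$ with
\[
\#\Lambda\ge x^2(\log x)^{-2-\epsilon}
\]
such that each $\lambda\in\Lambda$ is a slope of a smooth curve $X_\lambda$ over
$\Fbar$ which has genus at most $x(\log x)^{3+\epsilon}$ and at most
$(\log x)^{3+\epsilon}$ distinct slopes.
\end{lem}
\begin{proof}
Let $\Lambda$ consist of the fractions $i/(m-1)$, where $m$ is counted in
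\eqref{Artin}, $0<i<m-1$ and $\gcd(i,m-1)=1$. They are in lowest terms, so they
are distinct. Each $m$ contributes $\varphi(m-1)\gg x/\log\log x$ of them, which
gives the bound on $\#\Lambda$. Now apply Proposition \ref{Prescribed} with
$\epsilon/2$ in place of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Apply Lemma \ref{ManySlopes} with $x=g^{1/3}(\log g)^{2/3}$, and put
\[
s=\left\lfloor x^2(\log x)^{-5-2\epsilon}\right\rfloor.
\]
Any $s-1$ of the curves $X_\lambda$ have together fewer than $\#\Lambda$ distinct
slopes. Hence we can choose $\lambda_1,\ldots,\lambda_s\in\Lambda$ successively so
that $\lambda_i$ is a slope of none of $X_{\lambda_1},\ldots,X_{\lambda_{i-1}}$.
The sum of the genera of these $s$ curves is at most
\[
sx(\log x)^{3+\epsilon}\le x^3(\log x)^{-2-\epsilon}\le g
\]
for large $g$.

For $I\subset\{1,\ldots,s\}$, join the curves $X_{\lambda_i}$ ($i\in I$) in a chain,
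and attach ordinary elliptic curves to its end until the genus is $g$. The result
$X_I$ is a stable curve of compact type. Its Jacobian is the product of the
Jacobians of its components, so the multiplicities of the slopes add.

Let $I\ne I'$, and let $i$ be the largest index which lies in exactly one of them.
The components with indices greater than $i$ are the same in $X_I$ and $X_{I'}$.
Those with smaller indices, and the added elliptic curves, do not have the slope
$\lambda_i$. So $\lambda_i$ has different multiplicities in $X_I$ and $X_{I'}$.
This shows
\[
\log\cJ_p(g)\ge s\log2\gg g^{2/3}(\log g)^{-11/3-2\epsilon}.
\]
Since $11/3+2\epsilon<4$, the first assertion follows. The second follows from
$\cJ_p(g)\le\cN_{\rm sym}(g)$ and \eqref{Harashita}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Apply Lemma \ref{ManySlopes} with $x=g(\log g)^{-3-\epsilon}$. The curves
$X_\lambda$ have genus at most $g$, and
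$\#\Lambda\ge g^2(\log g)^{-8-3\epsilon}$. This gives the lower bound. In dimension
at most $g$, a slope other than $1/2$ has denominator at most $g$. This gives the
upper bound.
\end{proof}

\subsection{Proof of Theorem \ref{Main3}}

To obtain smooth curves we work with a single degree $m$. The difficulty is that
\eqref{Slope} sees only the multiset of values of $d$ on each orbit. We shall
perturb a steeply increasing function $d$ in many ways, keeping it increasing.
Then enough of the perturbation can be recovered from the polygon.

Let $\ell=2$ if $p$ is odd, and $\ell=3$ if $p=2$. Let $q$ be the largest power of
$\ell$ dividing $p^2-1$. Let $m=\ell^e$ with $e$ odd and large. We identify
$G=(\Z/m\Z)^\times$ with the set of integers in $(0,m)$ which are prime to $\ell$.
The element $p^2$ generates the subgroup $\{\tau\equiv1\bmod q\}$. Hence every
orbit in $G$ under multiplication by $p$ is a union of residue classes modulo $q$.
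In this subsection, constants may depend on $p$.

Put $\kappa=1+m/\ell$, which generates the kernel of
$G\to(\Z/\ell^{e-1}\Z)^\times$. For a function $\delta:G\to\C$, define
\[
u_\delta(\tau)=\ell\sum_{a\in G}\delta(a)
\left(B\left(\frac{\kappa a\tau}m\right)-B\left(\frac{a\tau}m\right)\right)
\qquad(\tau\in G).
\]
Put $\rho=\lfloor m/(2\ell q)\rfloor$ and $I_i=G\cap((i-1)q,iq)$, and consider the
linear map
\[
S:\C^G\to\C^\rho,\qquad
S(\delta)=\Bigl(\sum_{\tau\in I_i}u_\delta(\tau)\Bigr)_{1\le i\le\rho}.
\]

\begin{lem}\label{Rank}
The map $S$ is surjective.
\end{lem}
\begin{proof}
Let $\chi$ be an odd character of $G$ with $\chi(\kappa)\ne1$. It is primitive, so
the generalized Bernoulli number $B_{1,\chi}=\sum_a\chi(a)B(a/m)$ is a non-zero
multiple of $L(1,\overline\chi)\ne0$. We have
\[
u_\chi=\ell\,(\overline\chi(\kappa)-1)\,B_{1,\chi}\,\overline\chi.
\]
Hence every function in the span of these characters has the form $u_\delta$.
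That span consists of the odd functions $v$ on $G$ with
$\sum_{j=0}^{\ell-1}v(\kappa^j\tau)=0$ for all $\tau$.

Given $i\le\rho$, put $\tau_i=(i-1)q+1$. Let $v$ be $1$ at $\tau_i$ and
$-\kappa\tau_i$, be $-1$ at $-\tau_i$ and $\kappa\tau_i$, and be zero elsewhere.
Then $v$ lies in the span. These four points are distinct, and only $\tau_i$
belongs to $(0,m/(2\ell))$. So the $i$-th standard basis vector is in the image
of $S$.
\end{proof}

The next lemma uses the pigeonhole argument from Spencer's theorem on
discrepancy \cite{Sp}.

\begin{lem}\label{Perturbations}
There is a constant $A_0$ such that, for all large $m$, there is a set $\cD$ of at
least $2^{\rho/2-1}$ functions $\delta:G\to\{-1,0,1\}$ with the following
properties: $S$ is injective on $\cD$, and $|u_\delta(\tau)|\le A_0\sqrt m$ for all
$\delta\in\cD$ and $\tau\in G$.
\end{lem}
\begin{proof}
Choose $\delta\in\{0,1\}^G$ uniformly at random. Since $u_\delta=0$ for constant
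$\delta$, each $u_\delta(\tau)$ has mean zero. Its variance is at most
$\ell^2m/4$. By Markov's inequality, at least half of the $\delta$ satisfy
$\sum_\tau u_\delta(\tau)^2\le\ell^2m^2/2$.

Put $h=A_0\sqrt m$, and let $z_\delta(\tau)$ be an integer nearest to
$u_\delta(\tau)/h$. Then $|z_\delta(\tau)|\le4u_\delta(\tau)^2/h^2$. For the above
$\delta$ we get
\[
\sum_{\tau\in G}|z_\delta(\tau)|\le\eta m,\qquad\eta=2\ell^2/A_0^2.
\]
The number of integer vectors with this property is at most
$2^{\eta m}\binom{m+\lfloor\eta m\rfloor}{\lfloor\eta m\rfloor}$. As $\rho\gg m$, this
is at most $2^{\rho/2}$ if $A_0$ is a large enough constant. So $z_\delta$ is the
same for all $\delta$ in some set $\cE\subset\{0,1\}^G$ with
$\#\cE\ge2^{\#G-1-\rho/2}$.

By Lemma \ref{Rank}, there are $\rho$ coordinates of $\delta$ which are determined
by $S(\delta)$ and the other coordinates. Hence a fiber of $S$ contains at most
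$2^{\#G-\rho}$ points of $\{0,1\}^G$, and $S$ takes at least $2^{\rho/2-1}$ values on
$\cE$. Choose one element of $\cE$ for each value, and subtract a fixed
$\delta_0\in\cE$ from all of them. The resulting set $\cD$ has the required
properties, since $z_\delta=z_{\delta_0}$ implies $|u_{\delta-\delta_0}|\le h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Put $A=\lceil2A_0\sqrt m\rceil+2$. To $\delta\in\cD$ we attach the datum modulo $m$
with the following entries:
\begin{enumerate}
\item[(i)] $Am$ copies of $1$;
\item[(ii)] for each $a\in G$, $\ell(1-\delta(a))$ copies of $a$ and
$\ell(1+\delta(a))$ copies of $\kappa a$;
\item[(iii)] $s_1$ pairs $(1,-1)$, $s_2$ pairs $(\ell,-\ell)$ and $s_3$ triples
$(1,1,-2)$.
\end{enumerate}
Here $s_1,s_2\ge0$ and $s_3\in\{0,1\}$ do not depend on $\delta$, and $s_3=0$ if
$\ell=2$. The entries have sum zero, because $\sum_{a\in G}a\equiv0$ and
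$\ell(\kappa-1)\equiv0$ modulo $m$.

First we arrange that the genus is $g$. By \eqref{Genus}, the genus is
\[
g_m+s_1(m-1)+s_2(m-\ell)+s_3\frac{3(m-1)}2,
\]
where $g_m=(m-1)(Am+2\ell\,\#G-2)/2\asymp m^{5/2}$. If $\ell=2$, then $m-1$ and
$m-\ell$ are coprime. If $\ell=3$, their greatest common divisor is $2$, and
$3(m-1)/2$ is odd because $e$ is odd. In both cases every integer $g\ge g_m+2m^2$
is obtained from suitable $s_1,s_2,s_3$. Given a large $g$, we take the largest odd
$e$ for which this inequality holds. Then $m\gg g^{2/5}$, and so
$\log\#\cD\gg g^{2/5}$.

By Proposition \ref{Generic}, the generic polygon of each datum is the Newton
polygon of a smooth curve of genus $g$ over $\Fbar$. It remains to show that this
polygon determines $\delta$.

If $\ell$ divides $\tau$, then $\kappa\tau=\tau$, and $d(\tau)$ does not depend on
$\delta$. So the orbits outside $G$ contribute the same slopes for every $\delta$,
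and we may remove those slopes. For $\tau\in G$, formula \eqref{Signature} gives
\begin{equation}\label{Increasing}
d(\tau)=A\tau+u_\delta(\tau)+b(\tau).
\end{equation}
The function $b$ does not depend on $\delta$. It is constant apart from the
contribution of the triple, which is $1$ or $2$ when present. By the choice of $A$,
the function $d$ is strictly increasing on $G$.

All orbits $\fo\subset G$ have the same size $f$. Write the elements of $\fo$ as
$\tau_{\fo,1}<\cdots<\tau_{\fo,f}$. For $1\le k\le f$, the slope \eqref{Slope} is less
than $k/f$ if and only if $r\le d(\tau_{\fo,k})$. Hence the total multiplicity of
the remaining slopes less than $k/f$ is
\[
f\sum_{\fo\subset G}d(\tau_{\fo,k}).
\]
Each orbit has exactly $w=fq/m$ elements in each $I_i$. Summing over
$(i-1)w<k\le iw$, we see that the polygon determines $\sum_{\tau\in I_i}d(\tau)$ for
every $i$. By \eqref{Increasing} it determines $S(\delta)$, and therefore $\delta$.
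\end{proof}

\subsection{A variant}\label{SecVariant}

One may also fix the genus and let the characteristic vary, as in \cite{LMPT1}.
Then no result on Artin's conjecture is needed.

\begin{prop}
For each $g$, the lower bounds of Theorems \ref{Main1} and \ref{Main2} hold for all
$p$ in a set of primes whose natural density tends to $1$ as $g\to\infty$.
\end{prop}
\begin{proof}
Fix $x$. For the primes $m\in(x,2x)$, consider the conditions that $p$ is a
primitive root modulo $m$. By the Chinese remainder theorem and the prime number
theorem for progressions, they are independent with respect to the density of
primes $p$. Each has density $\varphi(m-1)/(m-1)\gg1/\log\log x$. So the number of
conditions satisfied has mean $\gg x/(\log x\log\log x)$, and its variance is at
most its mean. By Chebyshev's inequality, \eqref{Artin} holds with $a=p$ and $c=1$
for a set of primes $p$ of density $1-o(1)$. Each proof in Section \ref{SecProof12}
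uses one value of $x$, and its requirement that $g$ be large depends only on $c$.
\end{proof}

\section{The dimension count and a numerical example}\label{SecCompare}

\subsection{Strata of small codimension}

Regard a symmetric Newton polygon $\xi$ of height $2g$ as a function on $[0,2g]$.
By Oort's dimension formula \cite[Theorem 4.1]{O1}, its stratum in $\cA_g$ has
codimension
\begin{equation}\label{Codim}
\sum_{i=1}^g\lceil\xi(i)\rceil\ \ge\ \int_0^g\xi(x)\,dx.
\end{equation}

\begin{prop}\label{Likely}
The number of Newton strata of $\cA_g$ of codimension at most $3g-3$ is
$\exp(O(g^{1/3}(\log g)^2))$. Together they have $O(g\log g)$ distinct slopes.
\end{prop}
\begin{proof}
For such a stratum, the area under $\xi$ over $[0,g]$ is at most $3g$. The edges of
slope less than $1/2$ lie over $[0,g]$, and they determine $\xi$. An edge of width
$k$ and height $l\ge1$ among them has area at least $kl/2$ below it. So $kl\le6g$,
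which proves the second assertion.

For an integer $u\ge1$, suppose that $\xi$ has $n$ edges with slopes in
$[2^{-u-1},2^{-u})$. Their vectors $(k,l)$ are distinct and satisfy
$k\le2^{u+1}l$. At most $2^{u+1}y^2$ such vectors have $l\le y$. So at least half
of these edges have $l>(n/2^{u+2})^{1/2}$, and their total height $Y$ satisfies
$Y^2\ge n^3/2^{u+4}$. The $n$ edges are consecutive and have total width at least
$2^uY$. The area below them is therefore at least
\[
\frac12\cdot2^{-u-1}(2^uY)^2\ge\frac{n^3}{64}.
\]
Hence $n\ll g^{1/3}$. Positive slopes are at least $1/g$, so only $O(\log g)$ values
of $u$ occur. Thus $\xi$ is determined by $O(g^{1/3}\log g)$ edges, and each edge has
at most $g^2$ possible vectors.
\end{proof}

Since $2/5>1/3$, Theorem \ref{Main3} and Proposition \ref{Likely} give the following.

\begin{cor}
Fix $p$. Among the Newton strata of $\cA_g$ which contain the Jacobian of a smooth
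curve, the proportion having codimension at most $3g-3$ is at most
$\exp(-c_pg^{2/5}/2)$ for all large $g$.
\end{cor}

\subsection{A numerical example}

Take $m=11$ and let $p$ be a primitive root modulo $11$, for instance $p=2$. The
table is computed from \eqref{Signature}, \eqref{Slope} and \eqref{Codim}. Each
listed slope has multiplicity $10$.

\begin{center}
\begin{tabular}{|l|l|l|c|c|}\hline
datum & $d(1),\ldots,d(10)$ & $10\times$ slopes & $g$ & codim.\\ \hline\hline
$(1,2,3,5)$ & $0,1,1,1,1,1,1,1,1,2$ & $1,9$ & $10$ & $10$\\ \hline
$(1,1,1,8)$ & $0,0,0,1,1,1,1,2,2,2$ & $3,7$ & $10$ & $21$\\ \hline
$(1,1,1,1,7)$ & $0,0,1,1,1,2,2,2,3,3$ & $2,5,8$ & $15$ & $34$\\ \hline
$(1,1,1,1,1,6)$ & $0,0,1,1,2,2,3,3,4,4$ & $2,4,6,8$ & $20$ & $61$\\ \hline
\end{tabular}
\end{center}

Every fraction $i/10$ with $0<i<10$ appears with at most six branch points, which
illustrates Proposition \ref{Prescribed}. Each row has a slope which is absent from
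the rows above it, as in the proof of Theorem \ref{Main1}. The last row is already
an unlikely intersection, since $61>3\cdot20-3$.

\end{document}
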